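\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\cc{\mathbb C}
\def\kk{\mathbf k}
\def\la{\lambda}
\def\var{\varepsilon}
\def\wt{\widetilde}
\def\gen#1{\langle #1\rangle}

\title{On orbits of arbitrary period in complex analytic planar billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The complex version of Ivrii's conjecture asks for all collections of $k$ holomorphic curves in the complex Euclidean plane whose billiard has an open set of $k$-periodic orbits. A.~Glutsyuk answered this question for $k=3$ and $k=4$. We answer it for every $k$ and for arbitrary analytic mirrors, algebraic or transcendental: each such billiard is assembled from 4-reflective ones. In particular $k$ is even, as Glutsyuk conjectured. The proof also works for formal mirrors. As an application we obtain Plakhov's invisibility conjecture for piecewise $C^\infty$ planar bodies and any number of reflections.
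\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Main result: the classification of $k$-reflective complex analytic planar billiards}

V.~Ivrii \cite{Iv} conjectured that the periodic orbits of a smooth Euclidean billiard form a null set. This was proved for period three in \cite{Ry,Vo}, for period four in the plane in \cite{GK}, and for generic algebraic planar domains in \cite{We}. The general planar case is the subject of the recent preprint \cite{X}. I have not seen its proof and do not use it.

Glutsyuk \cite{G1} introduced a complex form of the question, in which counterexamples do exist. Equip $\cc^2$ with the form $dx^2+dy^2$. Each line on which this form does not vanish (a non-isotropic line) defines a symmetry of $\cc^2$. A line is reflected from a curve by the symmetry with respect to the tangent at an intersection point.

\begin{definition}
A {\it mirror} is a germ of holomorphic curve in $\cc^2$ other than an isotropic line. A {\it chain} of $k$ reflections is a sequence of lines $l_0,\dots,l_k$ depending holomorphically on two parameters, such that $l_0$ sweeps an open subset of the dual plane and $l_j$ is the reflection of $l_{j-1}$ from a mirror $a_j$ at a {\it vertex} $A_j\in a_j\cap l_{j-1}$. Chains are considered near a generic value of the parameters. A chain is {\it closed} if $l_k\equiv l_0$. The billiard $a_1,\dots,a_k$ is {\it $k$-reflective} if it has an open set of $k$-periodic orbits, that is, a closed chain with $A_j\not\equiv A_{j+1}$ for all $j$ modulo $k$.
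\end{definition}

{\bf Problem} \cite{G1,G3}. {\it Find all $k$-reflective billiards, for every $k$.}
\medskip

For $k=4$ the answer is given by \cite[Theorem 1.11]{G1} for algebraic mirrors and by \cite[Theorem 1.7]{G3} for analytic ones. Up to cyclic renaming, a billiard $a,b,c,d$ is 4-reflective exactly in the following cases:

1) $a=c$ is a line, and $b,d\neq a$ are symmetric with respect to it;

2) the mirrors are distinct lines through a point of $\mathbb{CP}^2$, and a rotation around this point (a translation, if the point is infinite) takes $(a,b)$ to $(d,c)$;

3) $a=c$ and $b=d$ are distinct confocal conics.

In \cite{G2} Glutsyuk conjectured that $k$ is never odd. He proved this for $k=3$, and for algebraic mirrors avoiding the two isotropic points at infinity. The known examples with more mirrors are surveyed in \cite[Section 6]{G3}.

\begin{definition}
A {\it cancellation} deletes from a chain two consecutive reflections with the same vertex. An {\it insertion} is the inverse operation. A {\it flip} of type 1), 2) or 3) replaces two consecutive reflections that form half of a family of quadrilateral orbits of this type by the other half of the family.
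\end{definition}

These operations do not change the first and last lines of a chain. A flip of type 1) carries a straight mirror past its neighbor, replacing the neighbor by its symmetric image. A flip of type 3) interchanges reflections from two distinct confocal conics. It can always be performed, by \cite[Theorem 1.11 and Proposition 2.14]{G1}.

\begin{theorem}\label{main}
A chain of reflections from complex analytic mirrors is closed if and only if it can be transformed into the empty chain by cancellations, insertions and flips of types 1)--3).
\end{theorem}

Insertions are needed only for straight mirrors. For curved mirrors a stronger statement holds.

\begin{theorem}\label{rational}
Suppose that the last line of a chain is a rational function of the first one. Then cancellations and flips of types 1) and 3) transform the chain into one whose mirrors are all lines. In particular, this rational map is induced by an isometry.
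\end{theorem}

\begin{corollary}\label{cor}
Complex analytic $k$-reflective billiards exist if and only if $k$ is even and $k\geq4$. In each of them the curved mirrors split into pairs of isometric curves. If no mirror is a line, then some two neighbor mirrors are distinct confocal conics.
\end{corollary}

\subsection{Plan of the proof and structure of the paper}

We move the straight mirrors to the end of a chain and make all possible cancellations. We then show that the first reflection of the remaining chain is {\it free}: the field generated by the rest of the chain imposes no condition on the choice of its vertex (Theorem \ref{free}). A chain with a free reflection cannot close up. Section 2 contains preparatory material.

Step 1 (Section 3). {\it Transcendental mirrors.} A vertex is either algebraic over a given differential field or independent of it. Two distinct vertices on one line are independent. So are two conjugate vertices separated by two reflections from the same mirror.

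Step 2 (Subsection 4.1). {\it Induction on the length of the chain.} For algebraic mirrors freeness means that a Galois group is the full symmetric group. This reduces to comparing discriminants modulo squares.

Step 3 (Subsections 4.2, 4.3). {\it A discriminant cannot be carried along a chain modulo squares,} except through confocal conics.

The main theorems are deduced in Subsection 4.4. Section 5 treats real smooth mirrors.

Two ideas come from \cite[Proposition 2.16 and Lemma 3.1]{G1}: to use the branching of a reflection at tangent lines, and to compare two continuations of one orbit. The use of discriminants in towers is familiar from the Galois theory of iterates \cite{Od}. Step 1 is modeled on the notions of minimal and disintegrated type in model theory. We also rely on a theorem of Bialy, Mironov and Glutsyuk, stated in Subsection 2.3.

\section{Preliminaries}

Until Subsection 4.4 no mirror is a line. A mirror is {\it transcendental} if it lies in no algebraic curve. An algebraic mirror is identified with its irreducible Zariski closure. The curve dual to $b$ is $b^*$, and $R_B$ is the reflection at a point $B\in b$. Lines of the dual plane are called {\it pencils}. Reflections preserve, up to sign, the standard area form $\omega$ on the space of lines.

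\subsection{Reflection near a tangent line}

Take a point of $b$ with non-isotropic tangent and non-zero curvature. Let $S$ be the surface germ of pairs $(B,l)$, where $B\in b\cap l$ and $l$ is close to this tangent. Its coordinates are the arc length $s$ of $B$ and the angle $\theta$ from $T_Bb$ to $l$. The reflection is $\rho(s,\theta)=(s,-\theta)$. The maps $\pi_0(B,l)=l$ and $\pi_1=\pi_0\circ\rho$ are folds along the curve $\theta=0$, which they send to $b^*$. Their deck involutions (cf.\ \cite{Me}) are
$$\sigma_0(s,\theta)=(s+c(s)\theta,-\theta)+O(\theta^2),\quad c\neq0,\qquad \sigma_1=\rho\sigma_0\rho .$$
Hence $\ker d\pi_0\neq\ker d\pi_1$ along $\theta=0$, and the square of the billiard map $\rho\sigma_0$ is
\begin{equation}\label{twist}
\sigma_1\sigma_0(s,\theta)=(s+2c(s)\theta,\theta)+O(\theta^2).
\end{equation}
This map has infinite order. {\it If it preserves a function $\eta=\theta\cdot(\text{unit})$, then all its holomorphic invariants are functions of $\eta$.} Indeed, the first non-constant coefficient $f_j$ of $f=\sum f_j(s)\eta^j$ would produce a non-zero term of order $\eta^{j+1}$ in $f\circ\sigma_1\sigma_0-f$.

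\subsection{Differential fields of vertices}

The functions describing a chain lie in a field with two commuting derivations. We work in an algebraically closed extension $\Omega$ of this differential field and enlarge it when necessary. Thus we may take copies of an extension that are algebraically independent, over its base, of any given field.

A {\it generic line} is a line $l=\{y=ux+v\}$ with $u,v\in\Omega$ and $du\wedge dv\neq0$. It defines the field $E(l)=\cc(u,v)$ and derivations $\partial_u,\partial_v$. We write $l\in P$ if $E(l)\subset P$. Such a field $P$ is {\it differential} if $\partial_u,\partial_v$ preserve it; this does not depend on the choice of $l\in P$. Two objects are {\it conjugate} over $P$ if a differential isomorphism over $P$ takes one to the other.

A {\it vertex of type $a$} on $l$ is a point $A=(x,y)\in l$ such that $dx\neq0$, $dx\wedge dy=0$, and the elements $x$, $y$, $y_i=d^iy/dx^i$ satisfy exactly the same polynomial relations over $\cc$ as on the mirror $a$. Set
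$$K_A=\cc(x,y,y_1,y_2,\dots),\qquad F_A=K_A(u),\qquad D_A=\partial_u-x\partial_v .$$
Since $x\,du+dv=(y_1-u)dx$, the derivation $D_A$ kills $K_A$. It rotates $l$ around $A$. The field $F_A$ is also generated by $K_A$ and $R_Al$. For a differential field $P\ni l$ we put $P\gen A=PK_A$. A vertex of transcendental type is transcendental over $E(l)$, because algebraic functions with $dx\wedge dy=0$ are algebraically dependent.

The following is a version of the argument of \cite[Proposition 2.1]{G3}.

\begin{proposition}\label{pencil}
Let a vertex $A'=(x',y')$ of transcendental type be algebraic over $F_A$. Then $D_Ax'=D_Ay'=0$. In particular, $A'$ is not a second vertex on the line $l$ of $A$.
\end{proposition}

\begin{proof}
Some monomials in $x',y'$ are linearly dependent over $K_A$. If $D_Ax'\neq0$, then $(D_Ax')^{-1}D_A$ kills $K_A$ and acts on $K_{A'}$ as $d/dx'$. So the Wronskian of these monomials vanishes and the mirror is algebraic, a contradiction. For a second vertex on $l$ one has $D_Ax'=(x'-x)\partial_vx'\neq0$.
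\end{proof}

\subsection{Discriminants and invariant algebraic curves}

We write $\alpha\sim\beta$ in a field $P$ if $\alpha/\beta$ is a non-zero square in $P$. A form $\alpha$ of even degree on the dual plane defines a square class $\alpha(l)$ in $E(l)$. A class is {\it odd} along a curve, or at a place, if its order there is odd. Let $q$ be the quadratic form $1+u^2$. Its zero set consists of the two isotropic pencils.

Let $b$ be an algebraic mirror of degree $d$. The Galois group of the $d$ points of $b\cap l$ over $E(l)$ is $S_d$ \cite[Chapter III, \S1]{ACGH}. Their discriminant is a form $\Delta_b$. It vanishes simply on $b^*$, and its other components are pencils through singular points of $b$. After some of the points are adjoined, the discriminant of the remaining ones is still equivalent to $\Delta_b$.

We use the following result, written in dual terms.

\begin{theorem}[\cite{BM}, {\cite[Theorem 1.25]{G4}}]\label{bmg}
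Let $b$ be an irreducible algebraic curve of degree at least two. Suppose that a non-constant rational function on the dual plane has poles only in $\{q=0\}$, and that its restriction to the pencil through a generic $B\in b$ is $R_B$-invariant. Then $b$ is a conic.
\end{theorem}

The next proposition is close to \cite{G5}. The algebraicity argument in it is Bolotin's \cite{Bo}.

\begin{proposition}\label{integral}
Let $\mathcal S$ be a finite non-empty set of irreducible algebraic curves in the dual plane, none of them an isotropic pencil. Suppose that the lines of $\mathcal S$ through a generic point $B$ of a mirror $b$ form an $R_B$-invariant set. Then $b$ is a conic.
\end{proposition}

\begin{proof}
Let $\Psi$ be the reduced equation of the union of these curves. On the pencil through $B$ all roots of $\Psi$ other than $T_Bb$ are simple. So the linear involution $R_B$ multiplies $\Psi$ by $\pm1$ and preserves $G=\Psi^2/q^{\deg\Psi}$. The restriction of $G$ to the pencil is therefore critical at $T_Bb$, where the pencil touches $b^*$. Thus $G$ is constant on $b^*$, the mirror is algebraic, and Theorem \ref{bmg} applies.
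\end{proof}

\begin{corollary}\label{onestep}
Let $B$ be a vertex of type $b$ on $l$, where $b$ is not a conic. If $\alpha(l)\sim\beta(R_Bl)$ in $F_B$, then $\alpha$ and $\beta$ can be odd only along isotropic pencils.
\end{corollary}

\begin{proof}
Take $\alpha,\beta$ squarefree. On the pencil through $B$ their non-tangent roots are simple, so $R_B$ exchanges those of $\alpha$ with those of $\beta$. Apply the proposition to the non-isotropic components of $\alpha\beta=0$.
\end{proof}

\begin{proposition}\label{cubic}
Let $b$ be a cubic and $b\cap l=\{B_1,B_2,B_3\}$. The class of $\prod_i\Delta_b(R_{B_i}l)$ in $E(l)$ is odd along a curve that is not an isotropic pencil.
\end{proposition}

\begin{proof}
Reflect each tangent line of $b$ at its third intersection point, and let $C$ be the curve of reflected lines. It suffices to show that a generic line of $C$ meets $b$ at three distinct points, and that its other two reflections avoid $\{\Delta_b=0\}$.

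The cubic has a smooth inflection point $O$, with tangent $L$. In a projective chart centered at $O$ it is $y=x^3+O(x^4)$. On the pencil through the point with $x=t$ use the coordinate $\xi=1/(1-\varrho)$, where $\varrho$ is the ratio of the slope of a line to the slope of the tangent. The reflection fixes the tangent $\xi=\infty$ and exchanges the lines through the isotropic points $I_1,I_2$. So it is $\xi\mapsto\xi(I_1)+\xi(I_2)-\xi$. As $t\to0$, the value $\xi(I)$ tends to $0$ if $I\notin L$, to $1$ if $I\in L\setminus O$, and to $3/2$ if $I=O$. Hence the reflection tends to $\xi\mapsto\kappa-\xi$, where $\kappa\in\{0,1,\frac32,2,\frac52\}$.

The other nearby tangent line through our point has $\varrho\to1/4$. Its reflection has $\varrho\to\varrho_0\in\{\frac74,4,-5,-\frac12,\frac17\}$. It meets $b$ again at the points $x\approx st$ with $s^2+s+1=3\varrho_0$. The discriminant of this equation is one of $18,45,-63,-9,-\frac97$. So the two roots are distinct, and neither $s$ nor $s^2$ is rational. At these points the line has $\varrho\to\varrho_0/s^2\notin\mathbb Q$, and after reflection the limit of $\varrho$ is still finite and not rational. These reflected lines tend to $L$, so they miss the singular point of $b$, if there is one. They are not tangent to $b$, since that would require $\varrho\to1$ or $\varrho\to1/4$.
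\end{proof}

\subsection{The billiard in a conic}

Conics $b,c$ are confocal if $\Delta_c\in\cc\Delta_b+\cc q$. Reflection from $b$ preserves $\la=\Delta_b/q$, and every reflection preserves the square class of $q$. Therefore
\begin{equation}\label{conf}
\Delta_c(R_Bl)\sim\Delta_c(l)\ \text{ in } F_B\quad\text{for $c$ confocal to $b$.}
\end{equation}
Oriented chords of $b$ form the surface $b\times b$, with function field $E(l)(\sqrt{\Delta_b})$. Let $\iota$ reverse a chord and let $\tau$ be the billiard map. It is birational, and $\iota\tau\iota=\tau^{-1}$. An irreducible curve in $b\times b$ is {\it horizontal} if $\la$ is non-constant on it. We regard curves as places of the function field, so that $\tau$ acts on them.

\begin{proposition}\label{orbit}
The $\tau$-orbit of a horizontal curve is infinite. If a class from $E(l)$ is odd at a place of this orbit, then that place is again a horizontal curve.
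\end{proposition}

\begin{proof}
If the curve were periodic, a power of $\tau$ would fix it pointwise and preserve $\la$ and $\omega$. Choose local coordinates $(\la,t)$ with $\omega=d\la\wedge dt$ and $t=0$ on the curve. They show that this power is the identity, contrary to (\ref{twist}).

The places of the orbit are points of a curve over $\cc(\la)$, namely the double cover of the conic $\{\Delta_b=\la q\}$ defined by $\sqrt{\la q}$. Those that are not curves in $b\times b$ lie over the zeros of $q$ on this conic, the {\it base points}. On the conic the $\tau$-invariant quadratic differential $(\omega/d\la)^2$ has the same poles as $1/q$. So on the cover it has poles exactly over the multiple base points, and the orbit avoids them. Over a simple base point the cover is ramified, and all classes from $E(l)$ are even.
\end{proof}

An {\it isotropic parabola} is a conic $z=w^2$ in affine coordinates $(w,z)$ with isotropic axes. For it we write lines as $z=uw+v$. Then $q=u$ and $\la=(u^2+4v)/u$. For the chord with endpoints $w_0,w_1$ set
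$$u=w_0+w_1=X^2,\qquad w_1-w_0=Xr,\qquad \la=r^2,\qquad Y=X/r .$$
The slopes of two consecutive chords have product $(2w_1)^2$. This gives
\begin{equation}\label{shift}
\tau:(X,r)\mapsto(X+r,r),\qquad Y\mapsto Y+1 .
\end{equation}
The place $Y=0$ lies over the simple base point $u=v=0$.

\begin{lemma}\label{moeb}
Let $C$ be horizontal and $N\geq2$. Suppose that $C$ and $\tau^NC$ are graphs of M\"obius maps $b\to b$ that are not involutions. Then $b$ is an isotropic parabola, and on $C$ either $Y$ is constant or $X(X+Nr)$ is a non-zero constant.
\end{lemma}

\begin{proof}
Let $w$ be a coordinate on $b\simeq\mathbb{CP}^1$, and let $w_0,w_1,\dots$ be the successive vertices, viewed as functions on $b\times b$. Then $\la=(w_{j+1}-w_j)^2/q(w_j,w_{j+1})$, where $q$ is symmetric and biquadratic. Write $q(w,w+d)=\Phi(w)+\frac12\Phi'(w)d+q_2(w)d^2$. The differences $d_\pm=w_{j\pm1}-w_j$ are the roots of
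\begin{equation}\label{quad}
(1-\la q_2(w_j))d^2-\tfrac12\la\Phi'(w_j)d-\la\Phi(w_j)=0 .
\end{equation}
Set $\Theta_j=(dw_j+dw_{j+1})/(w_{j+1}-w_j)$. Then $\Theta_j-\Theta_{j-1}=2(d_+^{-1}+d_-^{-1})dw_j+d\log(d_+d_-)$, and Vieta's formulas give
\begin{equation}\label{theta}
\Theta_N-\Theta_0=\sum_{j=1}^Nd\log\frac{\la}{1-\la q_2(w_j)} .
\end{equation}

Choose the coordinate $w$ generically and restrict everything to $C$. On a M\"obius graph the residues of $\Theta$ at the fixed points have sum zero, since its other residues are $1$ and $-1$. Its pole is double exactly at a double fixed point. Suppose that $\la$ vanishes at all fixed points of $C$. By (\ref{quad}) these parameter values also give fixed points of $\tau^NC$. They give all of them, because a double pole of $\Theta_0$ persists in $\Theta_N$. But the right side of (\ref{theta}) has positive residues there, a contradiction.

So $q(w_0,w_1)$ has a multiple zero at some fixed point $O$ of $C$. Then $\Phi(O)=0$ and $\Phi'(O)(dw_0+dw_1)=0$. The multiplier at $O$ is not $-1$, so $O$ is a multiple root of $\Phi$. By symmetry $\tau^NC$ also fixes a multiple root. The quartic $\Phi$ is the product of two non-proportional quadratics, whose roots are the contact points of the tangents from $I_1$ and from $I_2$. Moving $O$ to infinity, we may assume that $\Phi$ is $w^2$, $w^2-1$ or $w$. On $C$ the function $w_1$ is now affine in $w_0$.

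Let $\Phi=w^2-e$. The function $\mu=(w_1-w_0)^2/(w_0w_1-e)$ is a M\"obius function of $\la$, and $w_{j+1}+w_{j-1}=(2+\mu)w_j$. If $e=0$, then $w_{N+1}/w_0=(w_1/w_0)^{N+1}$ has degree at least three on $C$. If $e=1$, then $\mu$ has a pole at a finite point where $w_0w_1=1$, and $w_{N+1}$ has a pole of order at least $N$ there. Both are impossible, since $w_0$ and $w_{N+1}$ have degree one.

Thus $\Phi=w$ has a triple root. This means that $b$ touches the infinity line at an isotropic point, so $b$ is an isotropic parabola. On $C$ the function $u=X^2$ is a coordinate, and $Xr=\alpha u+c$. If $c=0$, then $Y$ is constant. Otherwise $X+Nr=(1+N\alpha)X+Nc/X$. Its square $w_N+w_{N+1}$ has degree one, since $\tau^NC$ fixes infinity. Hence $1+N\alpha=0$.
\end{proof}

\subsection{Two lemmas on square classes}

\begin{lemma}\label{descent}
Let $M=M_0\subset\dots\subset M_s=P$ be a tower of fields. Let $\mathcal B$ be the set of roots of a polynomial over $M$ of degree $d\geq3$ whose Galois group over $P$ is $S_d$. Suppose that each extension $M_r/M_{r-1}$ is regular, or has degree at most two, or has degree $n\geq3$ and a Galois closure with group $S_n$ that is linearly disjoint from $M_{r-1}(\mathcal B)$. Let $B\in\mathcal B$, and let $\delta\in M(B)$ be equivalent in $P(B)$ to some $\delta_+\in P$. Then $\delta$ is equivalent in $M(B)$ to an element of $M$.
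\end{lemma}

\begin{proof}
Write the conjugates of $\delta$ as $\delta_B=h_B^2\delta_+$, $B\in\mathcal B$, with conjugate elements $h_B\in P(B)$. Let $L$ be generated over $M$ by $\mathcal B$ and the roots $h_B\sqrt{\delta_+}$. The groups $G_r=\operatorname{Gal}(LM_r/M_r)$ consist of signed permutations and map onto $S_d$. Moreover $G_s\subset S_d\times\{\pm1\}$, where $-1$ changes all the signs.

An extension of the third kind does not decrease the group. Otherwise it would lie in $LM_{r-1}$, since it has no intermediate fields, and $S_n$ would be a quotient of the 2-group $\ker(G_{r-1}\to S_d)$. So $[G_{r-1}:G_r]\leq2$ for all $r$, and $G_s$ contains all elements of odd order of $G_0$.

Let $v\in G_0$ be a change of signs, and let $g\in G_s$ be an unsigned 3-cycle; all of these lie in $G_s$. The commutator $(vgv^{-1})g^{-1}$ lies in $G_s$ and changes zero or two signs. So it is trivial for every $g$, and $v=\pm1$. Hence $G_0\subset S_d\times\{\pm1\}$. The second projection is the character of some $\sqrt\gamma$ with $\gamma\in M$, and then $\delta\sim\gamma$ in $M(B)$.
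\end{proof}

\begin{lemma}\label{sharp}
Let $F\subset P$ be fields, and let $\Delta\in F$ be a non-square in $P$. Let $\delta\in F(\sqrt\Delta)$, with conjugate $\delta'$, be equivalent in $P(\sqrt\Delta)$ to some $\delta_+\in P$. Then $\beta=\delta\delta'$ is a square in $P$. If $\beta$ is not a square in $F$, there is $\delta^\sharp\in F(\sqrt\beta)$ such that
$$\delta^\sharp\sim\delta_+\text{ in }P,\qquad \delta^\sharp\sim\delta\text{ in }F(\sqrt\Delta,\sqrt\beta),\qquad N_{F(\sqrt\beta)/F}\,\delta^\sharp\sim\Delta\text{ in }F .$$
\end{lemma}

\begin{proof}
The first assertion follows by taking norms. The element $\gamma=\delta+\delta'+2\sqrt\beta$ satisfies $\gamma\delta=(\delta+\sqrt\beta)^2$ and has norm $(\delta-\delta')^2\sim\Delta$. Either $\gamma$ or $\gamma\Delta$ is equivalent to $\delta_+$ in $P$.
\end{proof}

\section{Independence of transcendental vertices}

\subsection{One vertex}

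\begin{lemma}\label{dich}
Let $A$ be a vertex on $l\in P$, where $P$ is a differential field. If $A$ is transcendental over $P$, then $F_A$ and $P$ are linearly disjoint over $E(l)$.
\end{lemma}

\begin{proof}
Let $C_P$ be the field of constants of $P$, and let $\mathcal K$ be the kernel of $D=D_A$ on $P(x)$. We first show that $\mathcal K=C_P(x,y)$.

Let $\bar\partial_u,\bar\partial_v$ act on $P(x)$ coefficientwise, so that $D=\bar\partial_u-x\bar\partial_v$. Let $\partial_x$ be the derivative over $P$. The derivations $\bar\partial_v$ and $\partial'=\partial_x-u\bar\partial_v$ kill $u$ and commute with $D$. So they preserve $\mathcal K$. Each $f\in\mathcal K$ is a rational function of $y=ux+v$ over $P$. Hence for some $N$ the Wronskian of the elements $y^i,y^if\in\mathcal K$, $0\leq i\leq N$, with respect to $\partial_x=\partial'+u\bar\partial_v$ vanishes. This Wronskian is a polynomial in $u$ over $\mathcal K$, and $u$ is transcendental over $\mathcal K$ because $Du=1$. Its top coefficient is the Wronskian with respect to $\bar\partial_v$, which therefore vanishes. So our elements are linearly dependent over $\mathcal K\cap\ker\bar\partial_v=C_P(x)$, and $f\in C_P(x,y)$.

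If $x,y_1,y_2,\dots$ are algebraically independent over $P$, the lemma is clear. Otherwise let $y_n$ be the first of them that is algebraic over $P(x,y_1,\dots,y_{n-1})$, and let $\Pi$ be its monic minimal polynomial. Since $D$ kills $x$ and all $y_i$, it kills the coefficients of $\Pi$. So they lie in $C_P(x,y,y_1,\dots,y_{n-1})$. The field $K_A$ has constants $\cc$ and is therefore linearly disjoint from $C_P$ over $\cc$. Thus $y_n$ has degree at most $\deg\Pi$ over $\cc(x,y,y_1,\dots,y_{n-1})$, and the higher derivatives are rational in $x,y,\dots,y_n$. The lemma follows.
\end{proof}

We will use three consequences. If $A$ is transcendental over $P$, then $P\gen A/P$ is regular: apply the lemma to the algebraic closure of $P$. All such vertices of a given type on $l$ are conjugate over $P$. Finally, if vertices $A,A'$ on lines of $P$ are transcendental over $P$ and $A'$ is algebraic over $P\gen A$, then $A$ is algebraic over $P\gen{A'}$. In this situation we call them {\it linked over $P$}.

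\subsection{Two vertices on one line}

The relations between $x,y,y_1,\dots$ on a transcendental mirror $a$ are either absent or follow from one differential equation. Proposition \ref{pencil} and the lemmas of this section hold, with the same proofs, over any field of constants $\kk$ containing its coefficients.

Let $\kk\subset\cc$ be countable. A {\it generic leaf} of type $a$ is a germ of holomorphic curve whose jet at the base point satisfies exactly these relations over $\kk$. Since $a^*$ is transcendental, any line $l_*$ that is generic over $\kk$ can be prescribed as its tangent. The jet can also be chosen algebraically independent over $\kk(l_*)$ of any given countable field. The Taylor series converges by Cauchy's theorem; if there is no equation, we choose its coefficients small.

\begin{remark}\label{tri}
Let a vertex $A'$ be meromorphic on a finite cover of a domain in the dual plane, branched along a curve $\Gamma$ that is not a pencil. Then $A'$ is non-constant along $\Gamma$. So near a generic point of $\Gamma$ it traces a smooth curve $a'$. If the lines of $\Gamma$ are transverse to $a'$, then $A'$ is a holomorphic function of the line. Otherwise $\Gamma=a'^*$, and $A'$ is one of the two intersection points near the contact point.
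\end{remark}

\begin{lemma}\label{two}
Two distinct vertices $A,A'$ on one line $l\in P$ are never linked over $P$.
\end{lemma}

\begin{proof}
Suppose they are. Replace $P$ by a differential subfield, finitely generated over $\mathbb Q$, that contains $u,v$ and the coefficients of all the equations involved. By Seidenberg's embedding theorem \cite{Se}, it is isomorphic to a field of meromorphic functions of $(u,v)$ on a domain. Let $\kk$ be its field of constants. Choose a point $l_*$ of the domain at which evaluation embeds $P$ into $\cc$. Take a generic leaf $\wt a$ of the type of $A$, tangent to $l_*$, whose jet is independent of $P(l_*)$ over $\kk(l_*)$. A line close to $l_*$ meets $\wt a$ at two points $A_\pm$. Let $F$ be the differential field generated by them over $\kk(u,v)$.

The fields $F$ and $P$ are algebraically independent over $\kk(u,v)$. Indeed, use the coordinates $x=x(A_+)$ and $t=u-y_1(x)$. Elements of $F$ are Laurent series in $t$ with coefficients in $K_{A_+}$. Given a relation over $F$ between elements of $P$, take its lowest term in $t$ and evaluate it at the base point. By the choice of the jet, these elements are dependent over $\kk(u,v)$.

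In particular $A_+$ is conjugate to $A$ over $P$. So it is linked to a vertex $\wt A'\neq A_+$ on the same line. Apply Remark \ref{tri} to $\wt A'$ and $\Gamma=\wt a^*$. Either $\wt A'=A_-$, or $\wt A'$ is single-valued near a generic point of $\Gamma$. In the second case continue around $\Gamma$ the equation of $A_+$ over $P\gen{\wt A'}$; it is also satisfied by $A_-$. In both cases $A_-$ is algebraic over $P\gen{A_+}$. By the independence just proved, it is algebraic over $F_{A_+}$. This contradicts Proposition \ref{pencil}.
\end{proof}

\begin{corollary}\label{birat}
Let $A,A'$ be linked over $P$, and let a differential subfield $P_0\subset P$ contain their lines. Then $P_0\gen A=P_0\gen{A'}$.
\end{corollary}

\begin{proof}
Suppose that $A'\notin P_0\gen A$. Take a conjugate $(P'',A'')$ of $(P,A')$ over $P_0\gen A$, algebraically independent of it over this field, with $A''\neq A'$. By Lemma \ref{dich}, $P''$ is independent of $P_0\gen A$ over $P_0$. Hence it is independent of $P\gen A$ over $P_0$, and $A$ is transcendental over $PP''$. Then $A'$ and $A''$ are linked over $PP''$ to $A$, and so to each other. They lie on one line, contrary to Lemma \ref{two}.
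\end{proof}

\subsection{Two vertices separated by reflections}

A {\it step} is either one reflection from a mirror that is not a conic, or $n\geq1$ consecutive reflections from one conic with no cancellation. A step starting from a given line is determined by its mirror, its first vertex and $n$.

\begin{lemma}\label{four}
Let $l_0,l_0'$ be obtained from a generic line $l$ by two steps of the same type $b$ and the same length, with first vertices $B\neq B'$. Put $P_0=F_BF_{B'}$. Let $A\in l_0$ and $A'\in l_0'$ be vertices of the same type $a$, transcendental over $P_0$. Then $P_0\gen A\neq P_0\gen{A'}$.
\end{lemma}

\begin{proof}
Assume that the two fields coincide.

{\bf Case 1: $b$ is algebraic.} Then $T:l_0\mapsto l_0'=\{y=u'x+v'\}$ is a local algebraic map, and $A'$ is algebraic over $F_A$. By Proposition \ref{pencil}, $x'=-D_Av'/D_Au'$ is killed by $D_A$. Since $x$ is transcendental over $P_0$, this is an identity in $x$. It says that $T$ takes every pencil to a pencil, so $T$ is projective.

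The variety of triples $(l,B,B')$ is irreducible. As $l$ tends to a tangent line and $B,B'$ merge, both $l_0$ and $l_0'$ tend to this line. So $T$ fixes $b^*$ pointwise and is the identity. For a conic this contradicts (\ref{twist}). For any other mirror it would give $B,B'\in l_0\neq l$, which is absurd.

Now let $b$ be transcendental. Take a countable field $\kk$ over which the types $a,b$ and the formulas relating $A$ and $A'$ are defined. By Lemmas \ref{dich} and \ref{two} we may realize $B,B',A$ on any generic leaves $\wt b,\wt b',\wt a$, provided that $B\neq B'$ and $A$ is transcendental over $P_0$.

Let $\wt b$ be tangent to a line $l_*$, and let $\wt b'$ be transverse to $l_*$. The reflection $R'$ from $\wt b'$ is biholomorphic near $l_*$. On the surface $S$ of Subsection 2.1 for $\wt b$ we have
$$l_0=\pi_0,\qquad l=\pi_1,\qquad l_0'=R'\circ\pi_1 ,$$
and $P_0$ is a countable field of meromorphic functions on $S$. We take $\wt a$ with $\wt a^*$ passing near $l_*$. Then $A$ lives on the double cover $\wt S\to S$ branched along $\Gamma=\pi_0^{-1}(\wt a^*)$. Functions algebraic over $P_0$ branch along only countably many curves. So $A$ is transcendental over $P_0$ if $\Gamma$ is not among them. The vertex $A'$ is meromorphic on $\wt S$. It is not meromorphic on $S$, because $A\in P_0\gen{A'}$.

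{\bf Case 2: generic leaves of types $a$ and $b$ can touch one line at distinct points.} Move $l_*$ to a generic point of $\wt b^*$, and let $\wt a$ touch $l_*$ at another point than $\wt b$ does. Then $\Gamma$ is not in the countable list above. It is smooth and tangent to $\ker d\pi_0$, so $\sigma_1\Gamma\neq\Gamma$. The germ $\wt S$ is smooth. The map $l_0'$ has degree four on it, and its branch locus consists of two smooth curves with simple tangency, $R'(\wt b^*)$ and $R'\pi_1(\Gamma)$.

The map $A':\wt S\to\mathbb{CP}^2$ has rank one and transcendental image. So it has no indeterminacy points, and it factors through the parametrization of an irreducible curve germ $\gamma$. Hence $l_0'$ factors through the surface $\{(z,l):\gamma(z)\in l\}$. The degree $\nu$ of this surface over the dual plane divides four.

If $\nu=1$, then $A'$ is a function on $S$, which is false. If $\nu=2$, then $\wt S$ is the compositum of two double covers of the dual plane, and $\Gamma$ is $\sigma_1$-invariant, which is also false. If $\nu=4$, the two surfaces have the same branch locus. For the second surface it consists of $\gamma^*$ and, only if $\gamma$ is singular, the pencil through $\gamma(0)$. So $\gamma$ is singular, while $\gamma^*$ is smooth and has simple tangency with a pencil. This contradicts biduality.

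{\bf Case 3: generic leaves with a common tangent always touch it at the same point.} Then the contact point is a rational function of the line, the same for $a$ and $b$. So the curves dual to leaves of both types belong to one foliation. Let $I$ be its local submersive first integral, with $I=0$ on $\wt b^*$. Let $b^\mu$ be the curve dual to $\{I=\mu\}$. It is a generic leaf for all but countably many $\mu$.

Choose $\wt b'=b^{\mu_0}$ with $\mu_0\neq0$ small. Then $R'(\wt b^*)$ is close to $\wt b^*$, so it is not a pencil. Shrink $S$ to a bidisk in the coordinates $(s,\eta)$, where $\eta^2=I\circ\pi_0$. Take $\wt a=b^\mu$ with $\mu$ generic and much smaller than $\mu_0$. Then $\wt S=\{t^2=\eta^2-\mu\}$.

By Remark \ref{tri}, the lines $l_0'$ along $\eta=\sqrt\mu$ are tangent to the curve traced by $A'$. This curve is some $b^{\mu'}$. The two points of $b^{\mu'}\cap l_0'$ correspond to the two values of $\sqrt{I(l_0')-\mu'}$, so this root is single-valued on $\wt S$. Thus $I(l_0')-\mu'$, which has a simple zero along $\eta=\sqrt\mu$, also vanishes along $\eta=-\sqrt\mu$. Varying $\mu$, we get $I\circ R'\circ\pi_1=\varphi(\eta^2)$. Here $\varphi'(0)\neq0$, since $\pi_1$ is a fold.

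So $\eta^2$ is invariant under $\sigma_0$ and $\sigma_1$, and the same holds for $(\eta\circ\rho)^2$. By Subsection 2.1, $\eta\circ\rho=\psi(\eta)$, where $\psi$ is an odd involution with $\psi'(0)=-1$. Hence $\psi(\eta)=-\eta$. This means that reflection from $\wt b$ preserves $I$. The same is true for every generic leaf $b^\mu$, and so for all small $\mu$.

We finish with an argument in the spirit of \cite{Po,AT}. Parametrize $\wt b$ by $\gamma(s)$. Let $V(s)=f(s)n(s)$ be the normal velocity of the family $b^\mu$ at $\mu=0$, where $n$ is the unit normal. By the first variation formula, the $\mu$-derivative of the reflection is the Hamiltonian field of $\pm2f(s)\sin\theta$. It preserves $I$, so $f(s)\sin\theta$ is a function of $\eta$. Applying $\rho$ shows that this function is odd. Therefore $\sigma_0$ changes its sign, that is,
$$(V(s)+V(s'))\cdot(\gamma(s)-\gamma(s'))=0\quad\text{for all } s,s' .$$
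Subtracting these equations for three non-collinear points $\gamma(s')$ shows that $V(s)$ is an affine function of $\gamma(s)$. For fixed $s'$ with $V(s')\neq0$ we then get a non-trivial equation of degree at most two for $\gamma(s)$. This contradicts the transcendence of $b$.
\end{proof}

\section{Freeness of reduced chains. End of the proof of Theorem \ref{main}}

\subsection{Reduced chains and the induction}

Divide a chain without cancellations into maximal steps. A {\it block} is a maximal series of consecutive steps whose mirrors are confocal conics. The chain is {\it reduced} if no sequence of flips of type 3) makes a cancellation possible, and the steps of each block have distinct conics. Reversing the chain, passing to a series of consecutive steps, and reordering a block by flips all preserve this property.

From now on $l_0,\dots,l_m$ are the lines separating the steps, $b_i$ is the mirror of step $i$, and $E_i=E(l_i)$. If $b_i$ is not a conic, $B_i$ is its vertex. Let $P_{i,j}$ be the differential field generated by $l_i$ and the steps $i+1,\dots,j$. If these steps belong to one block, then by (\ref{conf})
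\begin{equation}\label{block}
P_{i,j}=E_i\bigl(\sqrt{\Delta_{b_r}(l_i)}:i<r\leq j\bigr)=E_j\bigl(\sqrt{\Delta_{b_r}(l_j)}:i<r\leq j\bigr).
\end{equation}

If $b_1$ is algebraic, the {\it options} of the first step are the points of $b_1\cap l_1$, with $B_2$ omitted when $b_2=b_1$. There are at least two of them. The step is {\it free} if their Galois group over $P_{1,m}$ is the full symmetric group. If $b_1$ is transcendental, the step is {\it free} if $B_1$ is transcendental over $P_{1,m}$.

\begin{theorem}\label{free}
The first step of a reduced chain is free.
\end{theorem}

A form $\delta$ is {\it admissible} if it is the discriminant of an algebraic mirror or a non-empty product of discriminants of distinct confocal conics. Each admissible form is odd along a curve that is not a pencil. We prove the following three statements, for all reduced chains with $m\geq1$ steps, by a joint induction on $m$.

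\medskip
$(F_m)$ {\it The first step is free. If $m\geq2$ and $b_1,b_m$ are algebraic, then the splitting fields over $P_{1,m-1}$ of the options of the first and last steps are linearly disjoint, except when $m=2$ and $b_1=b_2$.}

\medskip
$(K_m)$ {\it Let $j=0$, or let $j=1$ and $b_1$ be a cubic. If $\alpha\in P_{0,j}$ is a square in $P_{0,m}$, then $\alpha\sim\beta(l_j)$ in $P_{0,j}$. Here $\beta=1$, or $\beta$ is a product of discriminants from a block beginning with step $j+1$, or $j=1$, $b_2=b_1$ and $\beta=\Delta_{b_1}$.}

\medskip
$(Q_m)$ {\it Put $T=P_{m-1,m}$ if $m\geq2$ and $b_m$ is a cubic, and $T=E_m$ otherwise. Let $\delta$ be admissible and not a product of discriminants of conics confocal to $b_1$. Then $\delta(l_0)$ is not equivalent in $P_{0,m}$ to an element of $T$.}
\medskip

Statement $(K_0)$ is trivial. Assume all three statements for shorter chains.

\begin{proof}[Proof of $(F_m)$]
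The case $m=1$ is contained in Subsections 2.2 and 2.3. So is the case $m=2$ with $b_1=b_2$ algebraic. In the other cases both end steps are free over $P_{1,m-1}$, by $(F_{m-1})$.

{\it Let $b_1$ be transcendental.} If $A=B_1$ is algebraic over $P_{1,m}$, then $b_m$ is transcendental and $A$ is linked to $B_m$ over $P_{1,m-1}$. By Lemma \ref{two}, $m\geq3$. The second step is free over $P_{2,m}$. So the first two steps have a conjugate over $P_{2,m}$ with a different second step. If $b_2$ is transcendental, choose it independent of $P_{1,m}$ over $P_{2,m}$. Mark this conjugate by primes. The vertex $B_m$ stays transcendental over $P=P_{1,m-1}P'_{1,2}$, by Lemma \ref{dich}. Both $A$ and $A'$ are linked to it over $P$, and hence to each other. Corollary \ref{birat} with $P_0=P_{1,2}P'_{1,2}$ now contradicts Lemma \ref{four}.

{\it Let $b_1$ be algebraic.} If $b_m$ is transcendental, then $P_{1,m}/P_{1,m-1}$ is regular and the Galois group does not change. Let $b_m$ be algebraic, and suppose that the two splitting fields are not linearly disjoint. Every non-trivial quotient of a symmetric group maps onto its sign quotient. So $\Delta_{b_1}(l_1)\sim\Delta_{b_m}(l_{m-1})$ in $P_{1,m-1}$. Let steps $1,\dots,j$ be the part of the first block that precedes step $m$; put $j=1$ if $b_1$ is not a conic. By (\ref{conf}) and (\ref{block}),
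$$\delta(l_j)\sim\Delta_{b_m}(l_{m-1})\ \text{ in } P_{j,m-1}$$
for an admissible $\delta$ that is odd along $b_1^*$. If $j<m-1$, this contradicts $(Q_{m-1-j})$. If $j=m-1$, it gives $b_m=b_1$. For a conic this contradicts reducedness, and otherwise it is the excepted case. So the fields are linearly disjoint, and the first step stays free.
\end{proof}

\begin{proof}[Proof of $(K_m)$]
Suppose that $\alpha$ first becomes a square in $P_{0,r}$, where $r>j$. By freeness, $P_{0,r}/P_{0,r-1}$ is regular or has no intermediate fields. So it is quadratic, and $\alpha\sim\Delta_{b_r}(l_{r-1})$ in $P_{0,r-1}$. Either $b_r=b_{r-1}$ is a cubic, and we put $s=r-1$; or $b_r$ is a conic, and we let its block begin with step $s+1$. By (\ref{conf}) and (\ref{block}), $\alpha\sim\beta(l_s)$ in $P_{0,s}$, where $\beta$ is the discriminant of the cubic or a non-empty product of discriminants from the block. Statement $(Q_s)$ for the reversed chain $l_s,\dots,l_0$ excludes $s>j$. So $s=j$.
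\end{proof}

It remains to prove $(Q_m)$. Put $b=b_1$ and suppose that
\begin{equation}\label{rel}
\delta(l_0)\sim\delta_+\ \text{ in } P_{0,m},\qquad \delta_+\in T\subset P_{1,m}.
\end{equation}

\subsection{Proof of $(Q_m)$ when the first mirror is not a conic}

{\bf Case 1: $b$ is transcendental.} The field $P_{0,1}$ is regular over $E_1$ and independent of $P_{1,m}$. Since $\delta(l_0)$ becomes a square over the algebraic closure of $P_{1,m}$, either it is a square already or $P_{0,1}(\sqrt{\delta(l_0)})$ is not regular over $E_1$. So $\delta(l_0)$ is equivalent in $P_{0,1}$ to an element of $E_1$, contrary to Corollary \ref{onestep}.

\medskip
For algebraic $b$ let $b\cap l_1=\{B_1,\dots,B_d\}$, where $B_2$ is the second vertex if $b_2=b$. Put $\delta_i=\delta(R_{B_i}l_1)$.

{\bf Case 2: the first step has at least three options.} By the statements $(F)$, Lemma \ref{descent} applies to the tower $P_{1,r}$. If $b_2\neq b$, the tower starts from $E_1$, and we again contradict Corollary \ref{onestep}.

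Let $b_2=b$, so that $d\geq4$ and the tower starts from $P_{1,2}$. The lemma gives $\delta_1\sim\delta_3$ in $E_1(B_1,\dots,B_d)$. By symmetry $\delta_1\sim\delta_2$ there. Hence
$$\delta_1\delta_2\sim\Delta_b(l_1)^\epsilon\ \text{ in } E_1(B_1,B_2),\qquad\epsilon\in\{0,1\}.$$
Let $\mathcal A$ be the set of non-isotropic curves along which $\delta$ is odd. Let $\mathcal S$ consist of $\mathcal A$ and of the curves obtained by reflecting lines of $\mathcal A$ at generic points of $b$. Take $C\in\mathcal S\setminus\mathcal A$. If $C$ is a pencil, it has just one line through a generic point of $b$, and this line reflects into $\mathcal A$. Otherwise, unless $C=b^*$ and $\epsilon=1$, the relation shows that the $\delta_i$ for the transverse intersection points all have the same parity along $C$. One of them is odd, so all these reflections of $C$ belong to $\mathcal A$.

Thus Proposition \ref{integral} gives a contradiction, unless $\epsilon=1$ and $b^*\notin\mathcal A$. So far we have used only that $\delta_+\in P_{1,m}$. In particular, in Case 2 the class $\Delta_b(l_0)$ is equivalent to no element of $P_{1,m}$.

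In the remaining situation $\Delta_b(l_1)\sim\delta(l_2)\delta_+$ in $P_{0,m}$. This also holds in $P_{1,m}$, since $P_{0,m}/P_{1,m}$ has no quadratic subextension. The right side lies in $P_{2,m}$. We have just excluded this for the chain $l_1,\dots,l_m$.

\medskip
{\bf Case 3: $b_2=b$ is a cubic.} By Lemma \ref{sharp}, $\delta_1\delta_3\in P_{1,2}$ is a square in $P_{1,m}$. So $\delta_1\delta_3\sim\beta(l_2)$ with $\beta$ as in $(K_{m-1})$. The norm $\nu=\delta_1\delta_2\delta_3\in E_1$ satisfies $\nu\sim(\delta\beta)(l_2)$ in $P_{1,2}$. By Corollary \ref{onestep}, $\nu$ and $\delta\beta$ are odd only along isotropic pencils. Hence $\beta\neq1$. Also $\beta\neq\Delta_b$, since otherwise $\delta=\Delta_b$, contrary to Proposition \ref{cubic}.

So $\beta$ comes from a block beginning with step 3, and $\delta_+\in P_{2,m}$. Put $M=E_2(\sqrt{\beta(l_2)})$. Lemma \ref{sharp} gives $\delta^\sharp\in M(B_2)$ equivalent to $\delta_+$ in $P_{2,m}(B_2)$. Lemma \ref{descent} applies to the tower $MP_{2,r}$ and the three points of $b\cap l_2$. So $\delta^\sharp$ is equivalent in $M(B_2)$ to an element of $M$. Taking norms to $P_{1,2}$, we find that $\Delta_b(l_1)$ is equivalent there to an element of $E_2$. This contradicts Corollary \ref{onestep}.

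\subsection{Proof of $(Q_m)$ when the first mirror is a conic}

Let the first step consist of $n$ reflections. Identify $P_{0,1}$ with $\cc(b\times b)$ so that $l_1$ is the chord and $\delta(l_0)=\delta\circ\tau^n$. By Lemma \ref{sharp} and $(K_{m-1})$,
\begin{equation}\label{norm}
(\delta\circ\tau^n)(\delta\circ\tau^{-n})\sim\beta(l_1)\ \text{ in }E_1,
\end{equation}
where $\beta$ is a product, possibly empty, of discriminants from the first block of the chain $l_1,\dots,l_m$.

{\bf Reduction to an isotropic parabola.} By hypothesis $\delta$ is odd along a horizontal curve. Consider the $\tau^n$-orbit of any such curve. It is infinite, and $\delta$ is odd at finitely many of its places. Let $C_-$ precede the first of these, and let $C_+=\tau^NC_-$ follow the last; thus $N\geq2$. By (\ref{norm}), $\beta$ is odd at $C_\pm$. By Proposition \ref{orbit}, $C_\pm$ are curves of chords tangent to conics whose discriminants divide $\beta$. We call all such conics {\it the conics of $\beta$}.

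Neither of $C_\pm$ is $\iota$-invariant. Otherwise $\iota$ would reverse the orbit about it while preserving $\delta$, contrary to extremality. The chords tangent to a conic form a curve of bidegree $(2,2)$. So $C_\pm$ are graphs of non-involutive M\"obius maps. By Lemma \ref{moeb}, $b$ is an isotropic parabola. We use the coordinates of (\ref{shift}).

For a branch of a curve of lines along which $u\to\infty$, set $p=\lim(-4v/u^2)=\lim(1-Y^{-2})$. We will use the following fact.

\medskip
$(*)$ {\it A dual conic having a branch with $p\neq0,\infty$ is given by $4v+pu^2+\alpha u+\alpha'=0$. It has no other branch with $u\to\infty$, and the confocal conics are obtained by changing $\alpha$.}
\medskip

If $Y$ is constant on $C_-$, then $(*)$ gives $Y=\pm N/2$ on $C_\pm$. Otherwise $\tau^jC_-$ is given by $(X-jr)(X+(N-j)r)=\mathrm{const}$, and $Y$ tends to $j$ or $j-N$ on its branches with $u\to\infty$. In both cases the conics of $\beta$ have a common value $p=p_0\in(0,1)$. Moreover, all branches with $u\to\infty$ of the curves $\tau^jC_-$, $0\leq j\leq N$, have real $p\leq p_0$.

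{\bf Passing through the conics of $\beta$.} Reorder the block so that these conics occupy the steps $2,\dots,h$. Put $M=P_{1,h}$. Let $\delta^\sharp\in E_1(\sqrt\beta)\subset M$ be given by Lemma \ref{sharp}, and let $\nu=N_{M/E_h}\delta^\sharp$. We have $\delta^\sharp\sim\delta_+\in P_{h,m}$, and by freeness $M$ and $P_{h,m}$ are linearly disjoint over $E_h$. So $\nu$ is a square in $P_{h,m}$. By $(K_{m-h})$ it is equivalent to a product of discriminants of confocal conics. We show that the curves along which $\nu$ is odd violate $(*)$.

The conics of the block are level curves $\la'=\la_c$ of a function
$$\la'=\frac{4v+p_0u^2}{p_0u}+\frac{\var^2}{u},\qquad\var\in\cc .$$
By (\ref{shift}), applied to these conics, the reflections preserve $\la'$ and act by $X\mapsto X\pm\sqrt{\la'-\la_c}$. Put $Y'=X/\sqrt{\la'}$. Along a branch with $\la'\to\infty$ they change $\lim Y'$ by integers. If also $u\to\infty$, then $Y'^{-2}\to1-p/p_0$.

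Suppose that $\delta^\sharp$ is odd over a non-isotropic curve other than $b^*$. Then so is $\delta\circ\tau^n$. The non-isotropic level curves of $\la$ are dual to conics confocal to $b$, and $\delta$ is even along them. So our curve comes from some $\tau^jC_-$, $0\leq j\leq N$, in one of the orbits above. Hence $\lim Y'$ is real or infinite on all its branches with $\la'\to\infty$.

On $b^*$, in contrast, $\la'=\kappa u+\var^2/u$ with $\kappa=1-1/p_0<0$. So $Y'\to1/\sqrt\kappa\notin\mathbb R$ as $u\to\infty$.

Since $\beta$ is a norm from $E_1(\sqrt{\Delta_b})$, the dual of each conic of $\beta$ splits in this extension. It therefore meets $b^*$ with even multiplicities. This means that $\kappa u^2-\la_cu+\var^2$ is a square, so that
$$\sqrt{\la'-\la_c}=\sqrt\kappa\,X\pm\var/X\quad\text{on } b^* .$$
Thus $\beta$ has one or two conics, and just one if $\var=0$. The curve $b^*$ splits completely in $M$. The norm of $\delta^\sharp$ from $E_1(\sqrt\beta)$ is $\Delta_b$. So $\delta^\sharp$ is odd on one component over $b^*$ if there is one conic. If there are two, it is odd on two components, which differ by the signs of both roots. On such a component the line $l_h$ has coordinate
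$$X_h=(1+k_1\sqrt\kappa)X+k_2\var/X,\qquad(k_1,k_2)\in\mathbb Z^2\setminus\{0\}.$$
For one conic $|k_1|=|k_2|$. For two conics the second component has the pair $(-k_1,-k_2)$.

On the image curve, the pole $u=\infty$ of $\la'$ gives a branch with $Y'\to k_1+1/\sqrt\kappa$, and hence $p\neq0,\infty$. The only other possible pole, $u=0$, gives $Y'\to k_2$. These poles are simple, so each component maps birationally onto its image. The two images, when there are two, are distinct, as the expansion
$$X_h^2=\kappa^{-1}(1+k_1\sqrt\kappa)^2\la'+2(1+k_1\sqrt\kappa)k_2\var+o(1),\qquad u\to\infty,$$
shows. No other place where $\delta^\sharp$ is odd has one of these images, because it has no branch with non-real $\lim Y'$. Therefore $\nu$ is odd along these images.

If $k_2\var\neq0$, one image has two branches with $X_h\to\infty$. If $k_2=0$, there are two images, with different values of $p$. Both contradict $(*)$.

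It remains to treat $\var=0$. Then $\beta=\Delta_c$, where $c^*$ is given by $Y=\pm N/2$. By (\ref{norm}), on the orbit joining these two places $\delta$ is odd exactly at $Y=-\frac N2+n,-\frac N2+3n,\dots,\frac N2-n$. It is even at $Y=0$, so this progression contains $\pm n$. Thus $\delta\circ\tau^n$ is odd at $Y=0$. Both $\Delta_b$ and $\Delta_c$ have order one at the base point $u=v=0$. So over this point $E_1(\sqrt{\Delta_b},\sqrt{\Delta_c})$ is unramified over $P_{0,1}$ and over $M$. Hence $\delta^\sharp$ is odd at $Y'=0$.

The integer values of $Y'$ at which $\delta^\sharp$ is odd therefore form a finite non-empty set. It is symmetric about zero, because $\Delta_b$ is even at these places. Let $Y_0$ be its maximum, and let step 2 consist of $n'$ reflections. Then $\nu$ is odd along the curve $Y'=Y_0+n'$. Its value of $p$ differs from that of the image of $b^*$ found above. This again contradicts $(*)$.

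Statement $(Q_m)$ is proved, and with it Theorem \ref{free}. \qed

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{rational}]
Move all straight mirrors to the end by flips of type 1). Shorten the curved part as much as possible by flips of type 3) and cancellations. Then collect equal conics within each block. We get a reduced chain $l_0,\dots,l_m$ with $l_m\in E_0$.

Suppose that $m\geq1$. By Theorem \ref{free} for the reversed chain, the last step has a different conjugate over $P_{0,m-1}$. This conjugate ends at a different line: this is clear for a single reflection, and follows from (\ref{twist}) for a conic. So $l_m\notin P_{0,m-1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The operations preserve the end lines, which proves sufficiency. By Theorem \ref{rational} it remains to treat a sequence $W$ of straight mirrors whose symmetries have product one. Its length is even. Two pairs of lines whose symmetries have the same non-trivial product either coincide or differ by a flip of type 1) or 2).

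Insert four lines $g',g,g,g'$ before $W$, with $g,g'$ generic. We shorten the part $g,g',W$ two mirrors at a time. At each stage it begins with a pair whose product is a generic rotation, with center $O$. If the next two lines coincide, cancel them. Otherwise let $O'\in\mathbb{CP}^2$ be their common point. By genericity the line $L=OO'$ is not isotropic. Flip the first pair so that it ends with $L$, flip the second so that it begins with $L$, and cancel. The product of the new first pair is again generic.

In the end one pair is left, with the same product as $g,g'$. Flip it to $g,g'$ and cancel the four remaining mirrors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The operations preserve the parity of $k$, and a closed chain with $k=2$ has equal vertices. For even $k\geq4$ take generic concurrent lines whose angles have zero alternating sum. In Theorem \ref{rational} flips replace curved mirrors by isometric ones, and cancellations remove them in equal pairs. If no mirror is a line, the first operation must be a flip of type 3).
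\end{proof}

\section{Application: smooth real mirrors and invisibility}

The proofs above use the given chain only through its differential field. So they remain valid for {\it formal} mirrors and chains, defined over the fraction field of $\cc[[s,t]]$.

Choose a unit vector $e_0$ along $l_0$, and let $e_j$ be its successive reflections. The {\it signed length} of a chain of $k$ reflections is
$$\Lambda=\sum_{j=1}^kA_j\cdot(e_{j-1}-e_j).$$
For a closed chain with $e_k=e_0$ it equals the signed perimeter $\sum_j(A_{j+1}-A_j)\cdot e_j$, with indices modulo $k$.

\begin{proposition}\label{length}
Every closed chain, analytic or formal, has $e_k=e_0$ and $\Lambda=0$.
\end{proposition}

\begin{proof}
By Theorem \ref{main} it suffices to check this for the 4-reflective billiards. Let $g$ be the composition of the symmetries with respect to the tangents at the vertices. Then $e_k=dg(e_0)$, and $\Lambda=Z\cdot e_0-g(Z)\cdot e_k$ for any point $Z$. For types 1) and 2), $g$ is the identity.

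For type 3) the family of orbits is irreducible. Its closure contains the quadrilaterals $ABCB$ whose edges are tangent to the mirror at $A$ and at $C$ \cite[Lemma 3.1 and Theorem 5.1]{G1}. For them the reflections at $A$ and $C$ fix the unit vector, and the two reflections at $B$ cancel. So $e_4=e_0$ on the whole family. Then $d\Lambda=\sum_j(A_{j+1}-A_j)\cdot de_j=0$, and hence $\Lambda=0$.
\end{proof}

\begin{theorem}\label{smooth}
Consider a local map of lines in $\mathbb R^2$ given by $k\geq1$ transverse reflections from $C^\infty$ arcs, with no restriction on the sides of reflection. For almost every line fixed by this map, $k$ is even, $e_k=e_0$ and $\Lambda=0$.
\end{theorem}

\begin{proof}
At almost every point of its zero set, a smooth function vanishes to infinite order. So at almost every fixed line the Taylor series form a closed formal chain. Apply Theorem \ref{main} and Proposition \ref{length}, and evaluate at the base point.
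\end{proof}

\begin{corollary}
In a planar billiard with piecewise $C^\infty$ boundary, bounded or not, the rays that return to their initial line after a finite positive number of transverse reflections form a null set.
\end{corollary}

\begin{proof}
These rays are covered by countably many local maps as in Theorem \ref{smooth}. For the usual reflection law $A_{j+1}-A_j=|A_jA_{j+1}|e_j$ for $1\leq j<k$. If $e_k=e_0$, then
$$\Lambda=\sum_{j=1}^{k-1}|A_jA_{j+1}|\,(1-e_j\cdot e_0)>0,$$
because $e_1\neq e_0$. So no such ray satisfies the conclusion of the theorem.
\end{proof}

In particular, a piecewise $C^\infty$ planar body cannot be invisible for a positive measure set of rays that hit it. This is the planar case of Plakhov's conjecture \cite[Conjecture 8.2]{Pl}; see \cite{G2,G3} for earlier partial results. The corollary also contains the planar Ivrii conjecture, for which I claim no priority in view of \cite{X}.

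\begin{thebibliography}{99}
\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris, {\it Geometry of algebraic curves, I}, Springer, 1985.
\bibitem{AT} M.~Arnold, S.~Tabachnikov, {\it Remarks on Joachimsthal integral and Poritsky property}, Arnold Math. J. 7 (2021).
\bibitem{BM} M.~Bialy, A.~E.~Mironov, {\it Angular billiard and algebraic Birkhoff conjecture}, Adv. Math. 313 (2017).
\bibitem{Bo} S.~V.~Bolotin, {\it Integrable Birkhoff billiards}, Moscow Univ. Mech. Bull. 45 (1990).
\bibitem{G1} A.~Glutsyuk, {\it On quadrilateral orbits in complex algebraic planar billiards}, Mosc. Math. J. 14 (2014), 239--289; arXiv:1309.1843.
\bibitem{G2} A.~Glutsyuk, {\it On odd-periodic orbits in complex planar billiards}, J. Dyn. Control Syst. 20 (2014); arXiv:1309.1849.
\bibitem{G3} A.~Glutsyuk, {\it On 4-reflective complex analytic planar billiards}, J. Geom. Anal. 27 (2017); arXiv:1405.5990.
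\bibitem{G4} A.~Glutsyuk, {\it On polynomially integrable Birkhoff billiards on surfaces of constant curvature}, J. Eur. Math. Soc. 23 (2021); arXiv:1706.04030.
\bibitem{G5} A.~Glutsyuk, {\it On complex algebraic caustics in planar and projective billiards}, arXiv:2509.11257.
\bibitem{GK} A.~Glutsyuk, Yu.~Kudryashov, {\it No planar billiard possesses an open set of quadrilateral trajectories}, J. Mod. Dyn. 6 (2012).
\bibitem{Iv} V.~Ya.~Ivrii, {\it The second term of the spectral asymptotics for a Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. 14 (1980).
\bibitem{Me} R.~B.~Melrose, {\it Equivalence of glancing hypersurfaces}, Invent. Math. 37 (1976).
\bibitem{Od} R.~W.~K.~Odoni, {\it The Galois theory of iterates and composites of polynomials}, Proc. London Math. Soc. 51 (1985).
\bibitem{Pl} A.~Plakhov, {\it Exterior billiards}, Springer, 2012.
\bibitem{Po} H.~Poritsky, {\it The billiard ball problem on a table with a convex boundary}, Ann. of Math. 51 (1950).
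\bibitem{Ry} M.~Rychlik, {\it Periodic points of the billiard ball map in a convex domain}, J. Differential Geom. 30 (1989).
\bibitem{Se} A.~Seidenberg, {\it Abstract differential algebra and the analytic case}, Proc. Amer. Math. Soc. 9 (1958); part II, 23 (1969).
\bibitem{Vo} Ya.~B.~Vorobets, {\it On the measure of the set of periodic points of a billiard}, Math. Notes 55 (1994).
\bibitem{We} M.~Weinreich, {\it The dynamical degree of billiards in an algebraic curve}, J. Geom. Anal. 35 (2025).
\bibitem{X} {\it Ivrii's conjecture and the two-term Weyl law in the plane}, preprint, arXiv:2612.30032 (2026).
\end{thebibliography}
\end{document}
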